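# Uniformly positive scalar curvature and a complete obstruction for noncompact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Gromov–Lawson–Rosenberg theorem for spin manifolds with arbitrary ends. In dimensions at least five, a complete metric of uniformly positive scalar curvature exists whenever the fundamental class vanishes in a connective $K$-homology group built from the fundamental groups of the neighborhoods of infinity. For a large class of groups the converse holds as well. We also disprove the corrected form of Gromov's compactness principle conjectured by Weinberger, Xie and Yu. Finally, we show that in each dimension $n\ge4$ the manifolds carrying such metrics form a complete analytic set, so that no Borel condition characterizes them.

## 1. Introduction

The scalar curvature $\kappa$ of a Riemannian manifold measures how far the volumes of small balls fall short of their Euclidean values. We call a metric *upsc* if it is complete and $\kappa$ is bounded below by a positive constant.

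For closed spin manifolds the existence problem has two halves. The Dirac operator supplies obstructions. The surgery theorem of Gromov–Lawson [GL1] and Schoen–Yau [SY], together with the work of Stolz [St] and of Jung and Führing [Fü], supplies metrics: in dimension $n\ge5$ it suffices that the fundamental class vanish in $ko_n(B\pi)$. When the two halves meet, one obtains the Gromov–Lawson–Rosenberg conjecture for $\pi$; see [RS]. A stable criterion for all $\pi$ was recently proved by Ma, Wang, Xie, Yu and Zhu [MWXYZ].

For noncompact manifolds, obstructions go back to Gromov–Lawson [GL2], and Block–Weinberger [BW] settled the case of arithmetic manifolds. Chang, Weinberger and Yu [CWY] constructed an index that allows the fundamental group to keep changing at infinity. They found that it has a $\varprojlim^1$ part, which no compact piece detects. The existence half has remained much less developed. It is understood for compact manifolds with boundary [CWY, RW], and there are results for tame ends and special constructions [WXY, Ch, Da]. In dimension three there is a classification [Wa].

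Gromov [Gr, §3.6.1] asked whether metrics with $\kappa\ge1$ on arbitrarily thick neighborhoods of all compact sets guarantee a upsc metric. Weinberger, Xie and Yu [WXY] used the index of [CWY] to answer no. They conjectured that the answer becomes yes when the $\varprojlim^1$ index vanishes.

In Section 2 we prove the existence half, with no hypothesis on the ends or the groups. An exhaustion $\{K_i\}$ of a spin manifold $M^n$ determines a filtered space $X$, whose stages classify the fundamental groups of the sets $M-K_i$. It also determines a class
$$[M]_{ko}\in ko_n^\infty(X).$$
For $n\ge5$, **the vanishing of this class implies that $M$ has a upsc metric** (Theorem 2.12). One cannot simply apply the compact theorems piece by piece, since the $\varprojlim^1$ phenomenon is exactly the failure of such choices to fit together. We apply them only once, to a universal example obtained by duality, and pull the result back to the noncompact manifold.

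In Section 3 we prove the converse when these groups satisfy the maximal Baum–Connes conjecture and have cohomological dimension at most $n+3$. In that case **$M$ has a upsc metric if and only if its periodic class $[M]_{KO}$ vanishes** (Theorem 3.4). This class is the topological counterpart of the index of [CWY]. With any finite bound on the cohomological dimensions, the same holds after multiplication by Bott manifolds.

The last two sections show that the theory cannot be simplified. In Section 4 we **disprove the conjecture of Weinberger, Xie and Yu**, in dimensions $4$ through $7$. In Section 5 we encode trees in manifolds and deduce that, for every $n\ge4$, **the set of $n$-manifolds with a upsc metric is complete analytic, hence not Borel**. Consequently no Borel condition added to Gromov's hypothesis yields a necessary and sufficient criterion.

We do not remove the Baum–Connes hypothesis from the converse, and we do not treat non-spin manifolds or nonuniformly positive scalar curvature.

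## 2. The fundamental class at infinity and an existence theorem

Manifolds are smooth and may be disconnected, except that $M$ always denotes a connected noncompact spin manifold. A metric is complete if every proper ray has infinite length. We write $\Omega_*$ for spin bordism and $D\colon MSpin\to ko$ for the Atiyah–Bott–Shapiro map.

**Definition 2.1.** A *filtered space* is a CW complex $X$ with subcomplexes $X=X_0\supseteq X_1\supseteq\cdots$. A map $Z\to X$ is *admissible* if, for each $i$, it sends the complement of some compact set into $X_i$. For a spectrum $h$, let $h_*^\infty(X)$ denote the homotopy groups of the cofiber of
$$\Psi\colon\prod_{i\ge1}h\wedge X_{i+}\longrightarrow\prod_{i\ge0}h\wedge X_{i+},\qquad \Psi(a)_i=a_i-a_{i+1},\quad a_0=0 .$$

Maps induced by inclusions are suppressed. By definition there is an exact sequence
$$\prod_{i\ge1}h_n(X_i)\xrightarrow{\ \Psi\ }\prod_{i\ge0}h_n(X_i)\xrightarrow{\ \iota\ }h_n^\infty(X)\xrightarrow{\ \partial\ }\prod_{i\ge1}h_{n-1}(X_i).\tag{2.2}$$
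A cofiber sequence of spectra induces a long exact sequence of the groups $h^\infty_*(X)$. The cofiber of $\Psi$ is the homotopy inverse limit of the spectra $h\wedge X/X_i$. Thus $h_n^\infty(X)$ lies in a Milnor sequence between $\varprojlim^1h_{n+1}(X,X_i)$ and $\varprojlim h_n(X,X_i)$, parallel to the one in [CWY, §3].

By the Pontryagin–Thom construction, a cycle for $\Omega^\infty_n(X)$ consists of closed spin $(n-1)$-manifolds $N_i\to X_i$, with $N_0=\emptyset$, and spin bordisms $W_i\to X_i$ from $N_i$ to $N_{i+1}$. Their union is a spin manifold $Z$ with an admissible map to $X$. Conversely, any such $Z$ can be cut in this way along a sufficiently fast exhaustion. The same applies to bordisms. So $\Omega_n^\infty(X)$ is the bordism group of possibly noncompact spin $n$-manifolds with admissible maps to $X$.

In these terms $\iota$ is disjoint union and $\partial[Z]=([N_i])_i$. Suppose that $N_i=\partial V_i$ over $X_i$, with $V_i$ compact and $V_0=\emptyset$. Attaching $V_i\times I$ to $Z\times I$ along a collar of $N_i\times\{1\}$ shows that
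$$[Z]=\iota\big((z_i)_i\big),\qquad z_i=[V_i\cup W_i\cup -V_{i+1}]\in\Omega_n(X_i).\tag{2.3}$$

A class in $\Omega_n^\infty(X)$ is *positive* if some representative has a upsc metric. The positive classes form a subgroup.

**Definition 2.4.** Let $\emptyset=K_0\subset K_1\subset\cdots$ be an exhaustion of $M$ by compact domains, and put $E_i=M-\operatorname{int}K_i$. A map $u\colon M\to X$ is *classifying* if, for every $i$,

1. $u(E_i)\subseteq X_i$;
2. the components of $X_i$ are aspherical;
3. $E_i\to X_i$ is bijective on components and on their fundamental groups.

We write $[M]\in\Omega_n^\infty(X)$ for the class of $u$, and $[M]_{ko}$, $[M]_{KO}$ for its images in $ko_n^\infty(X)$ and $KO_n^\infty(X)$.

A classifying map always exists. Start with $X_i=E_i$ and attach cells of dimension at least $3$ to kill the higher homotopy groups of every $X_i$. A cell attached to $X_i$ is also added to $X_0,\dots,X_{i-1}$. Repeat this countably many times.

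**Remark 2.5.** An admissible map to such an $X$ extends admissibly over any locally finite family of cells of dimension at least $3$. Suppose that $n\ge4$ and that $M$ is obtained from $Z$ by a locally finite family of spin surgeries on $0$- and $1$-spheres. The trace is $M\times I$ with handles of index at least $3$ attached. Hence $u$ extends over it, and $[M]=[Z]$.

**Lemma 2.6.** *The existence of a upsc metric is preserved by surgery on a locally finite family of disjoint spheres of codimension at least $3$.*

*Proof.* Let $Z$ be complete with $\kappa\ge1$, and choose a locally finite family of disjoint tubular neighborhoods of the spheres. The construction of [GL1] replaces each tube by a hypersurface of $Z\times\mathbb R$ that agrees with the tube near its boundary and ends in a cylinder. It then closes the cylinder with a compact cap. The loss in the lower bound for $\kappa$ can be made arbitrarily small (see [Sw]), so we keep $\kappa\ge\frac12$. We give every cylinder length at least $1$.

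A proper ray either crosses infinitely many cylinders or eventually stays outside the caps. Outside the caps, the projection to $Z$ is proper and does not increase lengths. In both cases the ray has infinite length. $\square$

**Proposition 2.7.** *Let $u\colon M^n\to X$ be classifying, with $n\ge4$, and suppose that $[M]$ is positive. Then the connected sum of $M$ with some locally finite family of copies of $S^2\times S^{n-2}$ has a upsc metric. If $n\ge5$, then so does $M$.*

*Proof.* Let $f\colon W\to X$ be an admissible bordism between $M$ and a upsc manifold $Z$. A triangulation gives a locally finite handle decomposition of $W$ relative to a collar $M\times I$, ordered by index. Let $W_2$ be the union of the collar and the handles of index at most $2$, and let $M_2$ be its outer boundary.

Seen from $Z$, the remaining handles have index at most $n-2$. They create spheres or perform surgeries of codimension at least $3$. Applying Lemma 2.6 once for each index, we get a upsc metric on $M_2$.

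Next we construct a proper retraction $r\colon W_2\to M$. Assign to each handle $H$ a level $\ell(H)$ such that

- $f(H)\subseteq X_{\ell(H)}$;
- $H$ meets the collar only over $E_{\ell(H)}$;
- $\ell(H)\le\ell(H')$ whenever $H$ is attached to $H'$.

Admissibility and local finiteness let us do this with $\ell(H)\to\infty$. Each map $E_\ell\to X_\ell$ is $2$-connected. So we can compress $f$ into $E_{\ell(H)}$ over each handle in turn, by a homotopy inside $X_{\ell(H)}$. The result is $r$.

We now enlarge $W_2$ in order to cancel its $0$- and $1$-handles. Join each $0$-handle by a new $1$-handle to a point of $M\times\{1\}$ near its image under $r$. These pairs cancel, and $r$ extends over them.

Each old $1$-handle now has a core $c$ with endpoints on the collar. Close $c$ up by a path following $r(c)$ backwards, and attach a new $2$-handle along the resulting circle, with the spin framing. This circle runs once over the given $1$-handle and over no other old one. Its image under $r$ contracts near $r(c)$, so $r$ extends again.

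Since $r$ is proper, the new handles form a locally finite family. By general position they miss the old $2$-handles. The new outer boundary $M_2'$ is obtained from $M_2$ by surgeries on $0$- and $1$-spheres, so it has a upsc metric.

After cancellation, the enlarged bordism is $M\times I$ with $2$-handles only. The proper retraction provides a locally finite family of null-homotopies in $M$ of their attaching circles.

Choose an exhaustion so fast that each null-homotopy lies in the interior of the union of two consecutive shells. As $n\ge4$, a generic homotopy of circles is an isotopy. Treat first the pairs of shells that begin at an even index, and then the others. Each step is an ambient isotopy supported in a locally finite family of disjoint compact sets. Together they move the circles to small unknotted circles in disjoint balls.

The bordism is spin, so the framings are the untwisted ones. Hence $M_2'$ is the connected sum of $M$ with copies of $S^2\times S^{n-2}$. If $n\ge5$, surgery on the $2$-spheres has codimension at least $3$ and returns $M$. $\square$

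To pass from bordism to $ko$, we need the form of the manifolds that generate the kernel of $D$.

**Definition 2.8.** Let $e\colon E\to U$ be a smooth map of closed manifolds.

(a) The map has *bundle type* if it factors through the base of a fiber bundle $E\to A$ whose fiber $P$ is closed with $\kappa\ge1$ and whose structure group acts by isometries.

(b) The map has *product type* if there are closed manifolds $P_1,\dots,P_m$ with $\kappa\ge1$, a metric on $E$, open sets $O_j\subseteq E$, and smooth functions $\chi_j\colon E\to[0,1]$ with the following properties.

- The support of $\chi_j$ lies in $O_j$, and $\max_j\chi_j=1$.
- Each $O_I=\bigcap_{j\in I}O_j$ is a Riemannian product $\prod_{j\in I}P_j\times A_I$, whose $P_j$-factors are those of $O_j$.
- On $O_I$, the map $e$ and the functions $\chi_j$ with $j\in I$ factor through $A_I$.

**Theorem 2.9** (Stolz [St, Theorem B]; Führing [Fü, §§2–3]). *Let $\xi$ lie in the kernel of $D\colon\Omega_*(U)\to ko_*(U)$. Then some odd multiple of $\xi$ is represented by a map of bundle type, and some multiple $2^b\xi$ is represented by a map of product type.*

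In Stolz's theorem the fiber is $\mathbb{HP}^2$. The manifolds of product type are Führing's singular $\mathcal P$-manifolds, a smooth form of Baas–Sullivan theory. One equips them with a metric compatible with the product structures and takes for $\chi_j$ cutoff functions of the collar coordinates.

**Lemma 2.10.** *Let $e\colon E\to U$ have bundle type or product type. Let $Z$ be any manifold, and let $Z\to U$ be transverse to $e$. Then $Y=Z\times_UE$ has a upsc metric.*

*Proof.* Choose a proper smooth function $\rho\colon Z\to[0,\infty)$ and a metric on $Z$ with $|d\rho|\le1$. Since $E$ is compact, $\rho$ is also proper on $Y$. Let $w=w(\rho)$ be a smooth function with values in $(0,1)$.

For product type, restrict the product metric of $Z\times E$ to $Y$. Over $O_I$ this is the Riemannian product of $\prod_{j\in I}P_j$ with $Z\times_UA_I$. Multiply the metric on each $P_j$-factor by $e^{2\varphi_j}$, where $\varphi_j=\chi_j\log w$.

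At a given point, let $I$ be the set of $j$ for which the point lies over $\operatorname{supp}\chi_j$. Nearby, the new metric is a multiply warped product over $Z\times_UA_I$. With $p_j=\dim P_j$, its scalar curvature is
$$\kappa=\kappa_{\rm base}+\sum_{j\in I}\big(e^{-2\varphi_j}\kappa_{P_j}-2p_j\Delta\varphi_j-p_j|d\varphi_j|^2\big)-\Big|\sum_{j\in I}p_j\,d\varphi_j\Big|^2 .$$
Since some $\chi_j$ equals $1$,
$$\kappa\ \ge\ w^{-2}-C(\rho)\Big(1+\log^2w+\frac{w'^2}{w^2}+\frac{|w''|}{w}\Big),$$
where $C$ is a positive continuous function independent of $w$.

For bundle type, $Y$ is a $P$-bundle over $Z\times_UA$. Take a connection metric with fibers scaled by $w$. O'Neill's formula gives the same inequality.

Let $w$ be a locally finite sum of bump functions on $[0,\infty)$, with positive coefficients so small that
$$w^2(1+\log^2w)+w'^2+w|w''|\le \frac1{2C}.$$
Then $\kappa\ge\frac12$. The proper function $\rho$ is still $1$-Lipschitz, so the metric is complete. $\square$

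**Proposition 2.11.** *For every filtered space $X$, the kernel of $D\colon\Omega_n^\infty(X)\to ko_n^\infty(X)$ consists of positive classes.*

*Proof.* Let $F$ be the fiber of $D\colon MSpin\to ko$. It is connective and of finite type, so we may take its $n$-skeleton $J$ to be finite. A class $x$ in the kernel comes from $F_n^\infty(X)$. The spectrum $F/J$ is $n$-connected, so (2.2) gives $(F/J)_n^\infty(X)=0$. Thus $x$ comes from $J_n^\infty(X)$.

Write $J\simeq\Sigma^{-k}\Sigma^\infty L$ for a finite pointed complex $L$. Let $U$ be the double of a regular neighborhood of $L$ in a Euclidean space. Then $U$ is closed and stably framed, and it retracts onto $L$. Hence $J$ is a retract of $\Sigma^{-k}\Sigma^\infty U_+$. We obtain a map
$$v\colon\Sigma^{-k}\Sigma^\infty U_+\to MSpin,\qquad Dv\simeq0,$$
and a class $\zeta\in(\Sigma^{-k}\Sigma^\infty U_+)^\infty_n(X)$ with $x=v_*\zeta$.

Geometrically, $\zeta$ is a stably framed $(n+k)$-manifold $Z$ with an admissible map to $X$ and a map to $U$. The class $v\in MSpin^k(U)$ is Poincaré dual to a class $\xi\in\Omega_{\dim U-k}(U)$ with $D\xi=0$.

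Suppose that $e\colon E\to U$ represents $a\xi$, for an integer $a$. Then $av$ is the Pontryagin–Thom map of $e$. After making $Z\to U$ transverse to $e$, we therefore have
$$ax=[\,Z\times_UE\to Z\to X\,].$$
By Theorem 2.9 and Lemma 2.10, the class $ax$ is positive for some odd $a$ and also for some power of two $a$. Since the positive classes form a subgroup, $x$ is positive. $\square$

**Theorem 2.12.** *Let $n\ge5$ and let $u\colon M^n\to X$ be classifying. Then $M$ has a upsc metric if and only if $[M]_{ko}$ is the image of a positive class. In particular, $M$ has a upsc metric whenever $[M]_{ko}=0$.*

*Proof.* Necessity is clear. If $[M]_{ko}=Dx$ with $x$ positive, then $[M]-x$ is positive by Proposition 2.11. So $[M]$ is positive, and Proposition 2.7 applies. $\square$

## 3. The Gromov–Lawson–Rosenberg conjecture for noncompact manifolds

All $C^*$-algebras in this section are real. Let $\mathbb B$ be a Bott manifold, that is, a simply connected closed spin $8$-manifold with $\widehat A(\mathbb B)=1$. Put $\beta=D[\mathbb B]$, so that $KO=ko[\beta^{-1}]$.

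**Definition 3.1.** A torsion-free group $G$ satisfies the *maximal Baum–Connes conjecture* if the assembly map
$$\mu\colon KO_*(BG)\to KO_*(C^*_{\max}G)$$
is bijective. An exhaustion of $M$ is *$d$-regular* if the fundamental group of every component of every $E_i$, including $E_0=M$, has cohomological dimension at most $d$ and satisfies this conjecture.

Torsion-free a-T-menable groups satisfy the conjecture [HK]. These include the torsion-free groups that are amenable, or that act properly on real or complex hyperbolic spaces. The conjecture also holds for countable torsion-free groups acting on trees with a-T-menable stabilizers. Indeed, these satisfy the Baum–Connes conjecture [Oy] and are $K$-amenable [Pi]. The real statements follow from the complex ones [BK]. Definition 3.1 places no condition on the homomorphisms between the groups.

We use two facts from index theory. Write $\alpha(N)=\mu([N]_{KO})$ for the index of a closed spin manifold $N\to BG$. For a disconnected aspherical target we take the direct sum over its components.

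**(I1)** ([Bu]; see also [XY].) Let $Z^m\to BG$ be a complete spin manifold with $\kappa$ uniformly positive outside a compact set. It has an index $\operatorname{ind}Z\in KO_m(C^*_{\max}G)$, which is natural in $G$ and vanishes if the metric is upsc. Suppose that $Z=V\cup_NZ'$, and that $V'$ is another filling of $N$ over $BG$, with $V$ and $V'$ compact. Then
$$\operatorname{ind}(V\cup_NZ')-\operatorname{ind}(V'\cup_NZ')=\alpha(V\cup_N-V').$$

**(I2)** Let $Z'\to BG$ be a complete spin manifold with compact boundary $N$ and uniformly positive scalar curvature. Then $\alpha(N)=0$. This follows from the band width estimate for flat $C^*$-algebra bundles [Ze, Theorem 3.1], applied to arbitrarily wide neighborhoods of $N$ in $Z'$.

The first fact controls the classes on which $\partial$ vanishes. The next proposition is a form of the vanishing theorem of [CWY].

**Proposition 3.2.** *Let $X$ be the target of a classifying map for a $d$-regular exhaustion. If $x\in\Omega_m^\infty(X)$ is positive and $\partial x=0$, then $x$ maps to zero in $KO_m^\infty(X)$.*

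*Proof.* Represent $x$ by a upsc manifold $Z=\bigcup W_i$, cut as in Section 2. Since $\partial x=0$, there are fillings $V_i$ and classes $z_i$ as in (2.3). Let $a_i$ be the index over $X_i$ of
$$V_i\cup W_i\cup W_{i+1}\cup\cdots .$$
By (I1), $a_0=0$ and $a_i-a_{i+1}=\alpha(z_i)$. The assembly maps are natural and bijective. So the image of $(z_i)_i$ in $\prod KO_m(X_i)$ equals $\Psi((\mu^{-1}a_i)_i)$, and $\iota$ kills it. $\square$

**Lemma 3.3.** *For each $m$ there is an $l$ such that $\beta^l\,ko_m(Y)\subseteq D\,\Omega_{m+8l}(Y)$ for every CW complex $Y$.*

*Proof.* Let $J$ be a finite $m$-skeleton of $ko$, and let $\eta\in ko^0(J)$ be its inclusion. Then $J_m(Y)\to ko_m(Y)$ is onto for every $Y$.

Hopkins and Hovey [HH] proved that $\Omega_*(-)\otimes_{\Omega_*}KO_*\cong KO_*(-)$. Moreover $\Omega_*\to ko_*$ is onto. Applying these facts to the Spanier–Whitehead dual of $J$ gives $l$ and $v\colon\Sigma^{8l}J\to MSpin$ with $Dv=\beta^l\eta$ in $KO^*(J)$. After increasing $l$, this equality holds in $ko^*(J)$. Smashing with $Y_+$ proves the lemma. $\square$

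**Theorem 3.4.** *Suppose that $M^n$ has a $d$-regular exhaustion, with classifying map $M\to X$. The following are equivalent:*

1. *$[M]_{KO}=0$ in $KO_n^\infty(X)$;*
2. *$M\times\mathbb B^k$ has a upsc metric for every $k\ge0$ with $n+8k\ge\max(5,d-3)$;*
3. *$M\times\mathbb B^k$ has a upsc metric for some $k\ge0$.*

*In particular, if $n\ge5$ and $d\le n+3$, then $M$ has a upsc metric if and only if $[M]_{KO}=0$.*

*Proof.* Let $C$ be the cofiber of $ko\to KO$. Its homotopy groups vanish in degrees greater than $-4$. The Atiyah–Hirzebruch spectral sequence gives $C_q(X_i)=0$ for $q\ge d-3$. Using (2.2), we conclude that for $m\ge d-3$ both maps
$$ko_{m-1}(X_i)\to KO_{m-1}(X_i),\qquad ko_m^\infty(X)\to KO_m^\infty(X)\tag{3.5}$$
are injective.

The composite $M\times\mathbb B^k\to M\to X$ is classifying, and its $ko$-class is $\beta^k[M]_{ko}$. So (1) implies (2), by (3.5) and Theorem 2.12. Clearly (2) implies (3).

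Assume (3). Multiplication by a large copy of $\mathbb B$ preserves upsc metrics, so we may suppose that $m=n+8k\ge d-3$. Put $x=[M\times\mathbb B^k]$.

Apply (I2) to $E_i\times\mathbb B^k$. Since $\mu$ is injective, each component of $\partial x$ vanishes in $KO_{m-1}(X_i)$. By (3.5) it vanishes in $ko_{m-1}(X_i)$. Therefore $Dx=\iota((y_i)_i)$ for some $y_i\in ko_m(X_i)$.

By Lemma 3.3 there is a single $l$ such that $\beta^ly_i=Dz_i$ for all $i$, with $z_i\in\Omega_{m+8l}(X_i)$. Put $x'=\iota((z_i)_i)$. The class $[\mathbb B]^lx-x'$ lies in the kernel of $D$, so it is positive by Proposition 2.11. The class $[\mathbb B]^lx$ is positive as well. Hence $x'$ is positive, and $\partial x'=0$.

By Proposition 3.2, the image of $x'$ in $KO^\infty_*(X)$ is zero. That image is $\beta^{k+l}[M]_{KO}$, and $\beta$ is invertible. This proves (1). $\square$

**Remark 3.6.** If all the inclusions $E_{i+1}\subset E_i$ are injective on fundamental groups, the proof works with reduced $C^*$-algebras. In that case the usual Baum–Connes conjecture can replace the maximal one.

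## 4. A manifold with vanishing index that violates compactness

**Definition 4.1.** A manifold $M$ satisfies *Gromov's condition* if, for every compact $V\subset M$ and every $R>0$, it has a possibly incomplete metric with $\kappa\ge1$ in which the closed $R$-neighborhood of $V$ is compact.

The conjecture of [WXY] asserts that a spin manifold with Gromov's condition and vanishing $\varprojlim^1$ index has a upsc metric. Our counterexample repeats the obstruction of Schick [Sc] infinitely often. All the copies depend on one circle, which is contractible through a compact set.

Let $n\ge4$, and choose points $p_j\in\mathbb R^{n-1}$ with $|p_j|=j$ for $j\ge1$. Form $Y$ by taking the connected sum of $\mathbb R^{n-1}$ with a torus $T_j\cong T^{n-1}$ near each $p_j$. Give $S^1$ its bounding spin structure. We perform two kinds of surgery on $Y\times S^1$:

- one on $\{0\}\times S^1$, with the product framing;
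- for each $j\ge1$, a spin surgery on a circle $c_j$ that winds three times around $S^1$ and lies over a small disk near $p_j$, disjoint from the torus summands.

Call the result $M$, and let $K_i$ be its part over the ball of radius $i+\frac12$, for $i\ge1$. If $F_i$ is the free product of the groups $\pi_1(T_j)$ with $j>i$, then
$$\pi_1(M)=F_0,\qquad \pi_1(E_i)=F_i\times\mathbb Z/3\quad(i\ge1).$$

**Theorem 4.2.** *Let $4\le n\le7$. The one-ended spin manifold $M^n$ has the following properties:*

1. *it satisfies Gromov's condition;*
2. *$M\times\mathbb B$ has a upsc metric;*
3. *$M$ has no upsc metric.*

*Proof.* (1) The boundary of $K_i$ is $S^{n-2}\times S^1$. Let $Q=K_i\cup(D^{n-1}\times S^1)$, and let $Y_i$ be $T_1\#\cdots\#T_i$ with an open disk removed. Then $Q$ is obtained from $\partial(Y_i\times D^2)$ by surgery on $c_1,\dots,c_i$.

The $(n+1)$-manifold $Y_i\times D^2$ has a handle decomposition with indices at most $n-2$. So $Q$ arises from a sphere by surgeries of codimension at least $3$, and it has positive scalar curvature. The interior of $K_i$ is the complement of a circle in $Q$. The construction of [GL1] gives it a complete metric with a cylindrical end, which we scale so that $\kappa\ge2$.

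Given $V$ and $R$, choose $i$ with $V\subset\operatorname{int}K_i$. Remove a small collar from $K_i$ to obtain a compact domain $A$ containing the $(R+1)$-neighborhood of $V$ in this metric. The set $M-A$ is connected and unbounded. The relation $\kappa>1$ is open and invariant under diffeomorphisms, and its formal solutions always extend. Gromov's relative $h$-principle [EM, §7.2] therefore extends the metric from $A$ to all of $M$ with $\kappa>1$. The closed $R$-neighborhood of $V$ remains inside $A$.

(2) Let $M\to X$ be classifying. By Remark 2.5, $[M]=[Y\times S^1]$. Take a model of $B\mathbb Z/3$ with finite skeleta and with $1$-skeleton $S^1$. The cube of the circle is trivial in each $\pi_1(X_i)$, and the $X_i$ are aspherical. So the map $Y\times S^1\to X$ extends admissibly over the product of $Y$ with any skeleton of $B\mathbb Z/3$.

The index of $S^1\times\mathbb B\to B\mathbb Z/3$ lies in $KO_9(\mathbb R[\mathbb Z/3])=KO_9(\mathbb R)$. It vanishes because $S^1\times\mathbb B$ is a spin boundary. The Gromov–Lawson–Rosenberg conjecture holds for $\mathbb Z/3$ [BGS]. Hence $S^1\times\mathbb B$ is bordant over $B\mathbb Z/3$ to a closed manifold $L$ of positive scalar curvature.

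It follows that $[M\times\mathbb B]=[Y\times L]$. This class is positive by Lemma 2.10, applied with $U$ a point. Proposition 2.7 now gives (2).

(3) We use the following form of minimal hypersurface descent [SY; GL2, §12]. Let $Q^n$ be a closed oriented Riemannian manifold with $n\le7$, and let $\theta_1,\dots,\theta_{n-2}\in H^1(Q;\mathbb Z)$ have nonzero product. Then the dual of that product is represented by a closed oriented immersed surface $\Sigma$ carrying a function $f$ with
$$2K_\Sigma+2\Delta f-|df|^2\ge\kappa_Q .\tag{4.3}$$
Here $e^{-f}$ is the product of the first eigenfunctions of the successive stability operators.

Suppose that $\kappa_Q\ge1$ on the intrinsic ball of radius $7$ about a point $p\in\Sigma$. We claim that the component of $p$ lies in this ball and is a sphere.

If the component leaves the ball, minimize $\int e^{-f}ds$ among curves from $p$ to the boundary of the ball. The minimizer has length at least $7$. By (4.3), its second variation inequality gives
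$$0\le\int e^{-f}\Big(\phi'^2-(K_\Sigma+\Delta f-f'')\phi^2\Big)\le\int e^{-f}\Big(\phi'^2-\big(\tfrac12+\tfrac12f'^2-f''\big)\phi^2\Big)$$
for $\phi$ vanishing at the endpoints. Substitute $\phi=e^{f/2}\psi$ and integrate by parts. The right side becomes
$$\int\Big(2\psi'^2-\big(\psi'+\tfrac12f'\psi\big)^2-\tfrac12\psi^2\Big).$$
Thus $\int\psi^2\le4\int\psi'^2$, and the length is at most $2\pi<7$, a contradiction. So the component lies in the ball. Integrating (4.3) shows that it is a sphere.

Now suppose that $M$ is complete with $\kappa\ge1$. Let $C_j\subset M$ be the product of the $j$th punctured torus with $S^1$. Choose $j$ so large that the closed $8$-neighborhood $\mathcal N$ of $C_j$ misses $K_1$.

The coordinates of $T_j$ give integral classes $\theta_1,\dots,\theta_{n-1}$ supported in $C_j$. The circle gives a class $a\in H^1(E_1;\mathbb Z/3)$. The product $\omega=\theta_{n-1}\smile a$ is supported in $C_j$, so it extends by zero over $M$, although $a$ does not extend.

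Let $Q$ be the double of a compact domain containing $\mathcal N$ in its interior. Give $Q$ any metric that agrees with the given one on $\mathcal N$, and extend the classes $\theta_k$ and $\omega$ by zero. Then
$$\langle\theta_1\cdots\theta_{n-2}\,\omega,[Q]\rangle=\pm1\in\mathbb Z/3 .$$
So $\omega$ is nonzero on some component $\Sigma_0$ of the surface $\Sigma$ above, and $\Sigma_0$ meets $C_j$. By the claim, $\Sigma_0$ is a sphere in $\mathcal N$. But on $\mathcal N$ the class $\omega$ is a product of two classes of degree one, so it vanishes on spheres. This contradiction proves (3). $\square$

**Corollary 4.4.** *The conjecture of Weinberger, Xie and Yu is false in dimensions $4$, $5$, $6$ and $7$.*

*Proof.* Multiplication by $\mathbb B$ acts on the index of [CWY] by Bott periodicity. By Theorem 4.2(2) and the vanishing theorem of [CWY, §3], the whole index of $M$ is zero, including its $\varprojlim^1$ part. Parts (1) and (3) then contradict the conjecture. $\square$

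## 5. A family of manifolds on which existence is not Borel

One might try to repair the compactness principle by adding further obstructions. We now show that no Borel condition can complete it, even for manifolds to which Theorem 3.4 applies. Descriptive set theory was applied to the functor $\varprojlim^1$ in [BLP]; here we realize its complexity geometrically.

Fix representatives of the countably many diffeomorphism classes of closed $(n-1)$-manifolds, and of compact bordisms between them relative to the boundary. A *code* is an infinite composable sequence $W_0,W_1,\dots$ of these bordisms, beginning at $\emptyset$. Every $n$-manifold is described by a code. With the product of the discrete topologies, the codes form a Polish space $\mathcal M_n$.

Any condition on finitely many $W_i$ defines a clopen set, whether or not it is decidable. So the Borel sets include all conditions obtained by countable conjunctions and disjunctions of statements about compact pieces.

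**Theorem 5.1.** *For every $n\ge4$, the set of codes of manifolds admitting a upsc metric is a complete analytic subset of $\mathcal M_n$. In particular it is not Borel. This remains true among one-ended spin manifolds with an $n$-regular exhaustion.*

A *tree* is a nonempty set $T\subseteq\mathbb N^{<\mathbb N}$ closed under taking initial segments. The trees with an infinite branch form a complete analytic set [Ke, 27.1]. We will construct a manifold $M_T$ that has a upsc metric exactly when $T$ has such a branch. The idea is that a torus at the root can be moved to infinity only along a branch.

Write $|v|$ for the length of $v\in\mathbb N^{<\mathbb N}$ and $v^-$ for its parent. Fix a bijection $\tau\colon\mathbb N^{<\mathbb N}\to\{0,1,2,\dots\}$ with $\tau(v^-)<\tau(v)$. Then $\tau(\emptyset)=0$ and $\tau(v)\ge|v|$.

Let $S$ consist of the letters
$$s_j\ \ (j\ge1),\qquad t_{v,k}\ \ (v\in T),\qquad b_{v,k}\ \ (v\in T,\ v\ne\emptyset),$$
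where $1\le k\le n$. For each $i\ge0$ we define a finite set $R_i$ of relations. It always contains $s_{i+1}=1$. If $v=\tau^{-1}(i)$ belongs to $T$, it also contains
$$[t_{v,k},t_{v,l}]=1,\qquad b_{v,k}\,s_{|v|}\,b_{v,k}^{-1}=t_{v^-,k}^{-1}\,t_{v,k}\qquad(1\le k,l\le n),\tag{5.2}$$
with the second family omitted for $v=\emptyset$. Put
$$G_i=\langle\,S\mid R_i,R_{i+1},\dots\rangle .$$
There are evident surjections $G_{i+1}\to G_i$. The single relation $s_j=1$ identifies every torus of level $j$ with its parent. This allows an infinitely branching tree to be encoded in a locally finite way.

**Lemma 5.3.** *Each $G_i$ has cohomological dimension at most $n$ and satisfies the maximal Baum–Connes conjecture. The space $H_n(G_i;\mathbb Q)$ has a basis of torus classes $e_v$, indexed by the $v\in T$ with $|v|\le i\le\tau(v)$. The map $H_n(G_{i+1};\mathbb Q)\to H_n(G_i;\mathbb Q)$ sends $e_v$ to $e_{v^-}$ if $|v|=i+1$, and to $e_v$ otherwise.*

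*Proof.* In $G_i$ we have $s_j=1$ for $j>i$. If $|v|>i$, then $\tau(v)>i$, so (5.2) gives $t_{v,k}=t_{v^-,k}$. Eliminate these generators. Their commutator relations follow from those of their ancestor of length $i$.

Let $A$ be the free product of the following groups:

- one copy of $\mathbb Z^n=\langle t_{v,1},\dots,t_{v,n}\rangle$ for each $v\in T$ with $|v|\le i\le\tau(v)$;
- the free group on $s_1,\dots,s_i$, the $t_{v,k}$ with $\tau(v)<i$, and the $b_{v,k}$ that no longer occur in a relation.

Each remaining relation conjugates $s_{|v|}$ to $t_{v^-,k}^{-1}t_{v,k}$ by its own letter $b_{v,k}$. Both elements have infinite order in $A$. Thus $G_i$ is a multiple HNN extension of the a-T-menable group $A$ over infinite cyclic subgroups.

This proves the first assertion. The Mayer–Vietoris sequence gives $H_n(G_i;\mathbb Q)=H_n(A;\mathbb Q)$, and the rest follows. $\square$

Let $V_i$ be the $n$-dimensional spin handlebody with one $0$-handle and with one $1$-handle for each letter occurring in $R_0,\dots,R_{i-1}$. We arrange that $V_i\subset\operatorname{int}V_{i+1}$ for $i\ge1$, and we define bordisms $W_i$ as follows.

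- For $i\ge1$, perform spin surgery in $V_{i+1}-\operatorname{int}V_i$ on circles representing the relators of $R_i$.
- For $i=0$, start with $V_1\#T^n$. Perform spin surgery on the relators of $R_0$, and on $n$ circles identifying the generators of $\pi_1(T^n)$ with the $t_{\emptyset,k}$.
- If $n=4$, also add one summand $S^2\times S^2$ to each $W_i$.

Put $M_T=\bigcup W_i$. It is spin and has one end. By van Kampen's theorem, $E_i=W_i\cup W_{i+1}\cup\cdots$ has fundamental group $G_i$. So this exhaustion is $n$-regular.

**Proposition 5.4.** *The manifold $M_T$ has a upsc metric if and only if $T$ has an infinite branch.*

*Proof.* Let $M_T\to X$ be classifying. Since $\pi_1(\partial V_i)=\pi_1(V_i)$, the $V_i$ serve as fillings in (2.3).

For $i\ge1$, the closed manifold $V_i\cup W_i\cup-V_{i+1}$ is obtained from the double of $V_{i+1}$ by spin surgeries on circles. It is therefore null-bordant over $X_i$. In the same way, $W_0\cup-V_1$ is bordant over $X_0$ to the root torus $z=[T^n\to X_0]$. Thus
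$$[M_T]=\iota(z,0,0,\dots).$$
By (2.2), this class vanishes in a theory $h$ exactly when there are classes $c_i\in h_n(X_i)$ such that $c_0$ is the image of $z$ and $c_{i+1}\mapsto c_i$ for all $i$.

Suppose that $T$ has a branch $v_0,v_1,\dots$, with $|v_i|=i$. The elements $t_{v_i,1},\dots,t_{v_i,n}$ commute in $G_i$ and define a map $T^n\to X_i$. With a fixed spin structure on $T^n$, these maps give such a sequence in $\Omega_n(X_i)$. So $[M_T]=0$, and for $n\ge5$ Proposition 2.7 gives a upsc metric.

For $n=4$, Proposition 2.7 gives a upsc metric after adding a locally finite family of summands $S^2\times S^2$. This does not change $M_T$, which already has infinitely many such summands. Indeed, in a one-ended $4$-manifold any two infinite locally finite families of points can be matched by a locally finite family of disjoint arcs, and the summands slide along these arcs.

Conversely, suppose that $M_T$ has a upsc metric. By Theorem 3.4, $[M_T]_{KO}=0$. The degree $n$ component of the Pontryagin character gives compatible classes $c_i\in H_n(G_i;\mathbb Q)$ with $c_0=e_\emptyset$.

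If $|v|<i$, then Lemma 5.3 shows that $e_v$ has the same coefficient in $c_j$ for all $j\ge i$. That coefficient is zero once $j>\tau(v)$. So $c_i$ is supported on vertices of length $i$.

The coefficient of such a vertex in $c_i$ is the sum of the coefficients of its children in $c_{i+1}$. Hence every vertex in the support of $c_i$ has a child in the support of $c_{i+1}$. Starting from the root, we obtain an infinite branch. $\square$

*Proof of Theorem 5.1.* The pairs consisting of a code and a sequence of smooth metrics on its pieces form a Polish space. Three conditions on such a pair are Borel: that the metrics fit together smoothly, that $\kappa\ge1$, and that $\operatorname{dist}(K_i,E_j)\to\infty$ as $j\to\infty$ for each $i$. The set in the theorem is the projection of the set they define, so it is analytic.

The piece $W_i$ of $M_T$ depends only on which of $\tau^{-1}(0),\dots,\tau^{-1}(i)$ belong to $T$. So $T\mapsto M_T$ defines a continuous map to $\mathcal M_n$. By Proposition 5.4, it reduces a complete analytic set to the set in the theorem. Its values are one-ended spin manifolds with $n$-regular exhaustions. $\square$
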